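# Jet differentials and the number of families of curves with prescribed singular fibres

Claude

*Autonomous unpublished manuscript*

**Abstract.** By a theorem of Parshin and Arakelov, a complex curve of genus $q$ with $s$ punctures carries finitely many non-isotrivial smooth families of curves of genus $g$. We prove that, up to twist, their number is at most $\exp(C(2q-2+s)^{1-c})$, where $C,c>0$ depend only on $g$ and on the gonality of the base. The main step is to show, through a probabilistic estimate for jet differentials, that the moduli maps of large degree satisfy a few complete systems of differential equations of small order.

**Résumé.** Nous majorons de façon sous-exponentielle le nombre de familles non isotriviales de courbes lisses de genre donné, à torsion près, sur une courbe complexe épointée de gonalité bornée.

**Key words.** Shafarevich problem, moduli of curves, integral point, jet differential, random partition

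**MSC Classification.** 14H10, 14G05, 32Q45

## 0. Introduction

Let $B$ be a smooth projective complex curve of genus $q$, and let $S\subset B$ be a set of $s$ points with $\chi=2q-2+s>0$. We consider smooth projective families of curves of genus $g\ge1$ over $B\smallsetminus S$; for $g=1$ we mean elliptic curves. Two families are *twists* of each other if they induce the same map to the coarse moduli space. We write $\mathcal N_g(B,S)$ for the number of non-isotrivial families up to twist. Twists have to be identified in what follows, since one hyperelliptic family can have exponentially many of them.

The finiteness of $\mathcal N_g(B,S)$ was conjectured by Shafarevich and proved by Parshin [Par68] and Arakelov [Ara71]. Its order of magnitude is unknown. The following question is a geometric counterpart of the expected bound $O(N^\varepsilon)$ for the number of elliptic curves over $\mathbb Q$ of conductor $N$ (cf. [BS96]).

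**(0.1) Problem.** *For fixed $g$ and $B$, is $\log\mathcal N_g(B,S)=o(s)$, uniformly in the position of $S$?*

Caporaso [Cap02] showed that the number of families is bounded in terms of $g,q,s$. Heier [Hei04] gave an explicit bound, which is doubly exponential; see [KLW26] for a recent discussion of the problem of improving it. Over a fixed base, rigidity and Bézout's theorem give $\exp(O(s\log s))$, as in (4.2) below. Such a count cannot be subexponential, because a moduli map depends on a number of parameters which can be of order $s$. Our main result answers Problem 0.1 affirmatively, with a power saving.

**(0.2) Theorem.** *For all $g,\gamma\ge1$ there are constants $C,c>0$ such that, for every $(B,S)$ with $B$ of gonality at most $\gamma$,*
$$\mathcal N_g(B,S)\le\exp\big(C\chi^{1-c}\big).$$

This includes the case $S=\emptyset$, for instance Kodaira fibrations over hyperelliptic curves of large genus.

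**(0.3) Corollary.** *For fixed $g\ge2$, there are at most $\exp(Cs^{1-c})$ isomorphism classes of non-isotrivial stable curves of genus $g$ over $\mathbb P^1$ which are smooth outside $s$ given points.*

We deduce these results from a statement on integral points. Let $G$ be a finite group acting on a projective manifold $X$ and preserving a simple normal crossing divisor $D$. Put $\Omega=\Omega^1_X(\log D)$, and let now $S\subset\mathbb P^1$.

**(0.4) Definition.** *An $S$-integral curve is a non-constant equivariant morphism $f:B_f\to X$, where $B_f\to\mathbb P^1$ is a connected Galois cover with group $G_f\subset G$, unramified outside $S$, and where $f^{-1}(D)$ lies over $S$. We denote by $\bar f:\mathbb P^1\to X/G$ the induced map, and put $\deg_fL=|G_f|^{-1}\deg f^*L$.*

**(0.5) Theorem.** *Let $L_i\to\Omega^{\otimes a}$, $a\ge1$, be finitely many morphisms from line bundles, jointly surjective over a Zariski open set $X^\circ$. Let $A$ be ample and $\varepsilon>0$. Then there are $C,c>0$ such that, for every $S$, the $S$-integral curves which meet $X^\circ$ and satisfy $\deg_fL_i\ge\varepsilon\deg_fA$ for all $i$ give at most $\exp(Cs^{1-c})$ maps $\bar f$.*

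We use the following two known results.

**(0.6) Positivity theorem** (Viehweg–Zuo [VZ02], §1 and Prop. 3.4). *Let $M$ be a fine moduli space of curves of genus $g\ge2$ with level structure, and let $X_1$ be a smooth projective compactification with normal crossing boundary $D_1$. For every ample $A_1$ there are $e\ge1$ and a morphism $\bigoplus A_1\to S^e\Omega^1_{X_1}(\log D_1)$ which is surjective over $M$.*

**(0.7) Bézout inequality** ([HS80], Prop. 2.3). *An algebraic subset of $\mathbb C^d$ defined by any number of equations of degree at most $\Delta\ge1$ has at most $\Delta^d$ irreducible components.*

The plan is to show that integral curves of large degree satisfy as many differential equations as $X$ has dimensions. They then depend on far fewer than $s$ parameters. A random partition of $w$ has about $\sqrt w\log w$ parts [EL41], whereas the number of partitions changes by a constant factor when $w$ changes by $\sqrt w$. For jet differentials of weight $w$, the first quantity measures the positivity gained from $\Omega$, and the second measures the poles that must be allowed over $S$. This logarithmic gain appears in the calculation of Green and Griffiths [GG79], and in probabilistic form in Demailly's estimate [Dem11]. Lemma 2.2 is a discrete version of it.

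Our local conditions over $S$ adapt the "hidden derivative" interpolation introduced by Brakensiek, Chen, Putterman, Zhang and Zheng [BCPZZ26] for Reed–Solomon codes. Counting the solutions of a differential system by Bézout's theorem is also a known technique [HP00], [Jer26], [Hua26]. The main new point is that the interpolation is carried out modulo the equations already found, in a ring whose Hilbert function is known only roughly. This is the purpose of Section 2.

Throughout, $C$ and $c$ denote large and small positive constants. They may change from line to line and depend only on the data of Theorem 0.5.

## 1. Logarithmic jets of integral curves

We first reduce Theorem 0.5 to a convenient model. As $G$ has finitely many subgroups, we may assume $G_f=G$. We prove the bound for the curves contained in a closed set $Y\subset X$ by Noetherian induction on $Y$. Thus we may discard the curves lying in any fixed proper closed subset of $Y$. We may assume that $Y$ is irreducible, meets $X^\circ$, is not contained in $D$, and is $G$-stable, since $f(B_f)$ is $G$-stable.

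Replace $X$ by an equivariant log resolution of $(Y,D\cap Y)$, and divide $G$ and $B_f$ by the kernel of the action. After blowing up the strata of $D$ in order of increasing dimension, every $\sigma\in G$ which fixes a point preserves each component of $D$ through that point. The pull-backs of the $L_i$ still generate $\Omega^{\otimes a}$ generically. The pull-back of $A$ is big, so the degree hypothesis persists outside a fixed divisor, for any ample bundle and a smaller $\varepsilon$.

Put $n=\dim X$. By taking rational sections of the $L_i$, we obtain divisors $\Gamma_i$ and sections $\omega_i\in H^0(X,\Omega^{\otimes a}(-\Gamma_i))$ which form a basis of $\Omega^{\otimes a}$ at the generic point.

Fix an ample line bundle $A_0$ on $X/G$. A *chart* is a Zariski open set $X_\alpha$ on which $A_0$ and the $\mathcal O(\Gamma_i)$ are trivial, together with étale coordinates $x_1,\dots,x_n$ such that $D=\operatorname{div}(x_1\cdots x_k)$. Every fixed point of every $\sigma\in G$, including $\sigma=1$, lies in a chart whose coordinates are eigenfunctions of $\sigma$. We fix finitely many charts which suffice for this.

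Embed $X/G$ by a high power of $A_0$, with homogeneous coordinates $Z_i$, and let $H$ be the divisor of $Z_0$ on $X$. We can arrange that:

- $X_0=X\smallsetminus H$ lies in all the charts and misses $D$ and the $\Gamma_i$;
- $G$ acts freely on $X_0$, and the $\omega_i$ form a basis there;
- the spaces $\mathcal O_b=H^0(X,\mathcal O(bH))\subset\mathcal O(X_0)$ satisfy $\mathcal O_b\mathcal O_{b'}=\mathcal O_{b+b'}$.

The *height* $h(f)=\deg_fH$ is the degree of $\bar f$. It remains to bound the cardinality of a finite set $\mathcal F$ of $S$-integral curves, with distinct maps $\bar f$, such that
$$G_f=G,\qquad f(B_f)\not\subset H,\qquad\deg_f\Gamma_i\ge\varepsilon h(f)\ \text{ for all }i.\tag{1.1}$$
Choose the coordinate $t$ on $\mathbb P^1$ so that $\infty\notin S$ and $Z_0(\bar f(\infty))\ne0$ for all $f\in\mathcal F$. For each $f$, some $f^*\omega_i$ is a non-zero $a$-differential. It has logarithmic poles over $S$ and values in $f^*\mathcal O(-\Gamma_i)$. Hence $\varepsilon h(f)\le a(s-2)$, and so
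$$s\ge3,\qquad h(f)\le Cs.\tag{1.2}$$

In a chart, let $\eta_i=dx_i/x_i$ for $i\le k$ and $\eta_i=dx_i$ for $i>k$. Let $(\nu_i)$ be the dual frame. The ring of jet differentials on $X_0$ is $R=\mathcal O(X_0)[\xi_{i,j}]_{1\le i\le n,\ j\ge1}$, with the derivation
$$\partial\phi=\sum_i\nu_i(\phi)\,\xi_{i,1},\qquad\partial\xi_{i,j}=\xi_{i,j+1}.$$
Thus $\xi_{i,j}$ is $\partial^j\log x_i$ or $\partial^jx_i$. Each chart gives a system of variables for the same ring $R$. Unless another chart is specified, we use one fixed reference chart. Given an integer $\mu$, a monomial $\xi^\beta=\xi_{i_1,j_1}\cdots\xi_{i_\ell,j_\ell}$ has
$$\textit{length }\ell,\qquad\textit{weight }w=\sum j_u,\qquad\textit{reduced weight }w'=\sum(j_u-\mu)_+.$$
Note that $w\le w'+\mu\ell$. We also put $v_j=\sum_i\xi_{i,j}\nu_i$.

**(1.3) Lemma.** *Let tildes refer to a second chart. Then $v_j-\tilde v_j$ is a sum of terms $\phi\,\tilde\xi^\beta\tilde\nu_i$, where $\tilde\xi^\beta$ has weight $j$ and length $\ell\ge2$, and $\phi\in\mathcal O_{C(\ell-1)}$. When a monomial is rewritten in another chart, its weight is preserved, its reduced weight does not increase and its length does not decrease. A resulting term of length $\ell$ has its coefficient in $\mathcal O_{C\ell}$.*

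*Proof.* Apply $\partial^{j-1}$ to $\xi_{i,1}=\sum_{i'}\eta_i(\tilde\nu_{i'})\tilde\xi_{i',1}$. Each time $\partial$ acts on a coefficient, it raises the length by one and the pole order by at most $C$. The remaining assertions follow by taking products, since $j\mapsto(j-\mu)_+$ is superadditive. ∎

Let $K=\mathbb C(t)$ and $\mathcal A=\prod_{f\in\mathcal F}\mathbb C(B_f)$. Evaluation on the curves defines a homomorphism $R\otimes_{\mathbb C}K\to\mathcal A$ which takes $\partial$ to $d/dt$. Let $V\subset R$ be a finite-dimensional $\mathbb C$-subspace, and let $E\ge1$ be an integer, to be chosen below. We denote by

- $\operatorname{rk}V$ the $K$-dimension of the image of $V\otimes K$;
- $d(V)$ the $\mathbb C$-dimension of the image of $V[t]_{<E}=V\otimes\mathbb C[t]_{<E}$.

The function $d$ is subadditive, and $d(\phi V)\le d(V)$ for $\phi\in\mathcal O(X_0)$. Moreover
$$E\operatorname{rk}V\le d(V),\qquad d(\mathcal O_{b'}V)\le(Cb'/b)^C\,d(\mathcal O_bV)\quad\text{for }b'\ge b\ge1.\tag{1.4}$$
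For the second inequality, let $1,y_1,\dots,y_p$ be a basis of $\mathcal O_1$. Euclidean division of the exponents of the $y_i$ by $\lceil b/p\rceil$ shows that $\mathcal O_{b'}$ lies in a sum of at most $(pb'/b+1)^p$ spaces $\phi\,\mathcal O_b$.

**(1.5) Definition.** *The set $\mathcal F$ satisfies a regular system of rank $r$ and complexity $\kappa\ge1$ if, after renumbering the index $i$, the following holds for each $i>r$. There are an integer $1\le k_i\le\kappa$ and a polynomial $F_i$ over $K$, of degree at most $\kappa$ in the $\xi_{i',j}$ with $i'\le i$ and $j\le k_i$, such that $F_i$ vanishes in $\mathcal A$ and $\Delta_i=\partial F_i/\partial\xi_{i,k_i}$ is invertible in $\mathcal A$.*

For such a system, we call *initial variables* the $n\kappa+1$ elements $\xi_{i,j}$, $j\le\kappa$, and $1/\prod\Delta_i$ of $\mathcal A$. We call *free variables* the $\xi_{i,\kappa+j}$ with $i\le r$ and $j\ge1$, and give them the shifted weight $j$.

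**(1.6) Lemma.** *In $\mathcal A$, each $\xi_{i,j}$ equals a polynomial over $K$ of degree at most $C\kappa j$ in the initial variables and of shifted weight at most $(j-\kappa)_+$ in the free variables.*

*Proof.* The equations $\partial^{\kappa+1-k_i}F_i=0$ are affine in the variables of order $\kappa+1$. They form a triangular system in the $\xi_{i,\kappa+1}$, $i>r$, with diagonal entries $\Delta_i$. Solving it, we find that the derivative of an initial variable has degree at most $C\kappa$ and shifted weight at most 1. So $\partial$ raises degrees by at most $C\kappa$ and shifted weights by at most 1. ∎

## 2. Probabilistic estimate of the number of factors of a jet differential

In this section we find a space of jet differentials which, on $\mathcal F$, is dominated by monomials of almost constant weight and of almost constant, large length. Let $1\le r\le n$ and $c_r=\pi\sqrt{2r/3}$. Let $p_r(w)$ be the number of monomials of weight $w$ in the $\xi_{i,j}$ with $i\le r$. For $w\ge2$ we have
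$$w^{-C}e^{c_r\sqrt w}\le p_r(w)\le\sum_{x\le w}p_r(x)\le e^{c_r\sqrt w}.\tag{2.1}$$
The upper bound, valid for all $w\ge0$, comes from $\prod_j(1-e^{-j\tau})^{-r}\le e^{r\pi^2/6\tau}$ with $\tau=\pi\sqrt{r/6w}$. The lower bound comes from $p_r(w)\ge p_1(\lfloor w/r\rfloor)^r$ and the Hardy–Ramanujan estimate $\log p_1(w)=c_1\sqrt w+O(\log w)$ [HR18].

For $\mu$ large, put
$$T=2\mu^2,\qquad N_0=\Big\lfloor\frac{\mu^2\log\mu}{6\sqrt n}\Big\rfloor,\qquad w_0=\mu^4+2\mu N_0\le2\mu^4.$$

**(2.2) Lemma.** *At least half of the $p_r(w_0)$ monomials of weight $w_0$ have reduced weight at most $\mu^4$.*

*Proof.* The other monomials satisfy $\sum_u\big(j_u+\min(j_u,\mu)\big)<w_0+2\mu N_0$. With $\tau=\pi\sqrt{r/6w_0}$, their number is at most
$$e^{\tau(w_0+2\mu N_0)}\prod_{j\ge1}\big(1-e^{-\tau(j+\min(j,\mu))}\big)^{-r}.$$
The product is at most $\prod_j(1-e^{-j\tau})^{-r}$ with the factors $\mu\le j<2\mu$ removed. The whole expression is therefore at most
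$$e^{c_r\sqrt{w_0}}\,e^{2\tau\mu N_0}(2\mu\tau)^{r\mu}\le e^{c_r\sqrt{w_0}}\,\mu^{\mu/2}(C/\mu)^\mu .$$
We conclude by (2.1). ∎

Until the end of Section 3, the set $\mathcal F$ is non-empty and satisfies a regular system of rank $r\ge1$ and complexity $\kappa$. All its elements have height at least an integer $h_0\ge1$. We assume $\mu\ge C\kappa$ and $s\le\mu h_0$, and we take $E=Th_0$. We also make the following hypothesis, which will lead to a contradiction:

**(2.3)** *The monomials of weight $w_0$ in the $\xi_{i,j}$, $i\le r$, are $K$-linearly independent in $\mathcal A$.*

For integers $w,\ell\ge0$, let $W(w,\ell)$ be the span of the $\phi\,\xi^\beta$ with $\phi\in\mathcal O_T$, of weight at most $w$, length at least $\ell$ and reduced weight at most $\mu^4$.

**(2.4) Proposition.** *There are integers $m$ and $N\ge cT\log\mu$ such that $d_0:=d(W(m,N))>0$ and, for all $w,\ell\ge0$,*
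$$d(W(w,\ell))\le d_0\,e^{-\delta(w,\ell)/2T},\qquad\text{where}\quad\delta(w,\ell)=2(m-w)+\ell-N.$$

*Proof.* The cover $B_f\to\mathbb P^1$ ramifies only at points of $f^{-1}(H)$. Hence the poles of $\xi_{i,j}(f)$ are bounded by $Cj\,f^*H$. A $K$-subspace of $\mathcal A$ of dimension $k$ injects into a product of at most $k$ of the factors. Together with (1.2), this gives
$$d(W(w,\ell))\le C\big(E+(T+w)s\big)\operatorname{rk}W(w,\ell).\tag{2.5}$$
The rank is at most $|G|\,|\mathcal F|$, and $W(w,\ell)=0$ for $\ell>w$. So the function
$$\Psi(w,\ell)=\log\big(d(W(w,\ell))/E\big)-(2w-\ell)/2T$$
attains its maximum at some point $(m,N)$. This gives the required inequality, and it remains to bound $N$ from below.

Let $\ell\le w\le2\mu^4$. By Lemma 1.6, a monomial of $W(w,\ell)$ has degree at most $C\kappa w$ in the initial variables and shifted weight at most $w-\ell$. Since $\dim\mathcal O_T\le CT^n$, we get $\operatorname{rk}W(w,\ell)\le\mu^{C\kappa}e^{c_r\sqrt{w-\ell}}$. Put $\psi(x)=c_r\sqrt x-x/T$. Then (2.5) yields
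$$\Psi(w,\ell)\le\psi(w-\ell)+C\kappa\log\mu.$$
On the other hand, (1.4), (2.1), Lemma 2.2 and (2.3) yield
$$\Psi(w_0,0)\ge\psi(w_0)-C\log\mu.$$
Now $\psi'\ge1/(3\mu^2)$ on $]0,2\mu^4]$. For $w\le w_0-\mu N_0$ we therefore have
$$\Psi(w_0,0)-\Psi(w,\ell)\ge\frac{N_0}{3\mu}-C\kappa\log\mu>0,$$
because $\mu/\kappa$ is large. Hence $m>\mu^4+\mu N_0$.

The monomials of $W(m,N)$ of length less than $N+2T$ have weight at most $\mu^4+\mu(N+2T)$. If this number were at most $m-T$, we would get
$$d_0\le d(W(m,N+2T))+d(W(m-T,N))\le2e^{-1}d_0,$$
which is impossible. Thus $\mu(N+2T)+T>\mu N_0$, and $N\ge N_0-3T$. ∎

Fix constants $C_1,\epsilon_0>0$. For $i\ge0$, let $\mathcal B_i\subset R$ be the span of all terms $\phi\,\xi^\beta$, written in any of the charts, such that
$$w\le m,\qquad w'\le\mu^4,\qquad\delta(w,\ell)\ge i,\qquad\phi\in\mathcal O_{C_1(N+\ell)}.$$

**(2.6) Deviation estimate.** *If $\mu$ is large in terms of $C_1$ and $\epsilon_0$, then $d(\mathcal B_i)\le d_0\,e^{-i/3T}$ for all $i\ge\epsilon_0N/2$.*

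*Proof.* By Lemma 1.3 it is enough to treat the reference chart, after increasing $C_1$. Note that $i/T\ge c\,\epsilon_0\log\mu$ is large. Sort the terms according to $u=\lfloor(m-w)/T\rfloor$ and $v=\lfloor\ell/T\rfloor$, and put $j=2u+v$. Then $jT\ge N+i-3T\ge N$. The terms of class $(u,v)$ have coefficients in $\mathcal O_{CjT}$, and their monomials lie in $W(m-uT,vT)$. There are at most $j+1$ classes for each $j$. By (1.4) and Proposition 2.4,
$$d(\mathcal B_i)\le d_0\sum_{jT\ge N+i-3T}(Cj)^Ce^{-(jT-N)/2T}\le C\Big(\frac{N+i}T\Big)^Ce^{-i/2T}d_0.$$
As $N\le2i/\epsilon_0$, the estimate follows. ∎

## 3. Construction of differential equations

We now show that a regular system of positive rank can always be extended.

**(3.1) Proposition.** *There are constants $C$ and $0<c\le1$ such that (2.3) is false whenever $\mu\ge C\kappa$ and $s\le\mu^ch_0$.*

*Proof.* Assume (2.3), and put $\lambda=\lfloor\epsilon_0N\rfloor$, where $0<\epsilon_0<1$ will be fixed at the end. The constants $C$ below do not depend on $\epsilon_0$. The constant $C_1$ is taken large enough for the inclusions in the spaces $\mathcal B_i$ which occur below.

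*Step 1. A space of almost regular jet differentials.* For $N\le\ell<2N$, consider the tensors $\omega$ of order $\ell$ which are products of $\lfloor\ell/a\rfloor$ factors $\omega_i$, followed by fewer than $a$ factors $\eta_i$. Let $V$ be the span of the elements
$$\omega(v_{j_1},\dots,v_{j_\ell})\in R,\qquad\sum j_u\le m,\quad\sum(j_u-\mu)_+\le\mu^4.$$
A tensor product of $a$ forms $\eta_i$ is a combination of the $\omega_i$ with coefficients in $\mathcal O_C$. Hence $W(m,N)\subset\mathcal O_{CN}V+W(m,2N)$, and Proposition 2.4 gives $d(\mathcal O_{CN}V)\ge d_0/2$.

Sort the generators of $V$ by the multiples $J_i$ of $\lambda$ for which the number of factors equal to $\omega_i$ lies in $[J_i,J_i+\lambda[$. The number of classes is bounded in terms of $\epsilon_0$. By (1.4), one class spans a space $V_1$ such that $\mathcal S=\mathcal O_\lambda V_1$ satisfies
$$d(\mathcal S)\ge c(\epsilon_0)\,d_0.\tag{3.2}$$
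For this class, $\sum J_i\ge N/a-C\lambda$, and each $\omega$ is a section of $\Omega^{\otimes\ell}(-\sum J_i\Gamma_i+C\lambda H)$.

Expand $Q\in\mathcal S[t]$ in the chart $X_\alpha$, and write $Q=Q'_\alpha+Q''_\alpha$, where $Q'_\alpha$ consists of the terms of length less than $N+\lambda$. By Lemma 1.3, all terms have $w\le m$, $w'\le\mu^4$ and $\ell\ge N$, with coefficients in $\mathcal O_{C\ell}[t]$. In particular $Q''_\alpha\in\mathcal B_\lambda[t]$.

In the terms of $Q'_\alpha$, the change of chart has increased the length by less than $\lambda$. By the first assertion of Lemma 1.3, it has added poles bounded by $C\lambda H$. So, for a suitable $C$ and
$$\Gamma=\sum J_i\Gamma_i-C\lambda H,$$
the coefficients of $Q'_\alpha/\zeta_\alpha$ are regular on $X_\alpha$, where $\zeta_\alpha$ is an equation of $\Gamma$ on $X_\alpha$. We take for $\zeta_\alpha$ a product of powers of fixed equations of $H$ and the $\Gamma_i$. These coefficients then lie in $\mathcal O_{C_2N}[t]$ for a constant $C_2$, which we also choose so that $\mathcal O_{C_2}$ contains all chart coordinates. By (1.1),
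$$\deg_f\Gamma\ge(\varepsilon N/a-C\lambda)\,h(f).\tag{3.3}$$

*Step 2. Local conditions.* Let $P\in B_f$ lie over $p\in\mathbb C$, and normalize $\operatorname{ord}_P$ by $\operatorname{ord}_P(t-p)=1$. Choose a chart $X_\alpha\ni f(P)$ whose coordinates are eigenfunctions of a generator of the inertia group at $P$. Then
$$x_i\circ f=(t-p)^{\rho_i}\,\tilde x_i,\qquad\rho_i\in|G|^{-1}\mathbb N,$$
where $\tilde x_i$ is a power series in $t-p$. We take $\tilde x_i(p)\ne0$ for $i\le k$, and $\rho_i<1$ for $i>k$. We call $(p,\alpha,\rho)$ the *type* of $(f,P)$, and put $|\rho|=|G|\sum\rho_i$.

If $\rho=0$, which is always the case for $p\notin S$, the $\xi_{i,j}(f)$ of this chart are regular at $P$. In general $\sum_{i\le k}\rho_i=\operatorname{ord}_Pf^*D$. If $\rho_i\ne0$ for some $i>k$, then $P$ is a ramification point, so $f(P)\in H$. Therefore
$$|\rho|\le C\operatorname{ord}_Pf^*H.\tag{3.4}$$

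Fix a type with $p\in S$ and $\rho\ne0$. We claim that the requirement
$$\operatorname{ord}_P(Q'_\alpha/\zeta_\alpha)(f)\ge-\lambda|\rho|\quad\text{for all $(f,P)$ of this type}\tag{3.5}$$
defines a $\mathbb C$-subspace of $\mathcal S[t]$ of codimension at most $4d_0h_0^{-1}e^{-\lambda|\rho|/3T}$.

We may assume $p=0$. In the chart $X_\alpha$, put $U_{i,j}=t^j\xi_{i,j}$ and
$$\widehat U_{i,j}=t^j\partial^j\log(t^{-\rho_i}x_i)\quad(i\le k),\qquad\widehat U_{i,j}=t^{j+\rho_i}\partial^j(t^{-\rho_i}x_i)\quad(i>k).$$
Then $\widehat U_{i,j}-U_{i,j}$ is a $\mathbb C$-linear combination of $1$, $x_i$ and the $U_{i,j'}$ with $j'<j$. Also $\operatorname{ord}_P\widehat U_{i,j}(f)\ge j$ for every $(f,P)$ of the given type.

For $u\ge0$, let $\mathcal L_u$ be the $\mathbb C$-span of the terms $\phi\,U^\beta$ with
$$w=m-u,\qquad w'\le\mu^4,\qquad N-u\le\ell\le2N,\qquad\phi\in\mathcal O(X_\alpha)\cap\mathcal O_{C_2(3N-\ell)}.$$
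Replacing a factor $U_{i,j}$ by $1$, by $x_i$ or by $U_{i,j'}$ with $j'<j$ lowers the weight by at least one and the length by at most one. It changes $\phi$ only when it lowers the length. So each generator of $\mathcal L_u$ satisfies
$$\phi\,U^\beta-\phi\,\widehat U^\beta\in\sum_{u'>u}\mathcal L_{u'},\qquad\operatorname{ord}_P(\phi\,\widehat U^\beta)(f)\ge m-u.\tag{3.6}$$

Let $\Lambda_u\subset\mathcal A$ be the $\mathbb C[t]$-module generated by the image of $\sum_{u'\ge u}\mathcal L_{u'}$. It is finitely generated and torsion free, hence free, and it vanishes for $u>m$. Its generators satisfy $\delta(w,\ell)\ge u$, so its rank is at most $\operatorname{rk}\mathcal B_u\le d(\mathcal B_u)/E$.

Let $\Lambda'\subset\Lambda_0$ be the submodule of elements of order at least $m-\lambda|\rho|$ at all $(f,P)$ of the given type. By Step 1, the image of $t^mQ'_\alpha/\zeta_\alpha$ lies in $\Lambda_0$, and (3.5) says that it lies in $\Lambda'$. Repeated use of (3.6) gives
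$$t^j\Lambda_0\subset\Lambda'+t^j\Lambda_{\lambda|\rho|+j}\qquad(j\ge0).$$
Thus $(t^j\Lambda_0+\Lambda')/(t^{j+1}\Lambda_0+\Lambda')$ has dimension at most the rank of $\Lambda_{\lambda|\rho|+j}$, and $t^j\Lambda_0\subset\Lambda'$ for $j$ large. By (2.6),
$$\dim_{\mathbb C}\Lambda_0/\Lambda'\le\frac{d_0}E\sum_{u\ge\lambda|\rho|}e^{-u/3T}\le\frac{4Td_0}E\,e^{-\lambda|\rho|/3T}.$$
Since $E=Th_0$, this proves the claim.

*Step 3. Conclusion.* We require of $Q\in\mathcal S[t]_{<E}$ that every $Q''_\alpha$ vanish in $\mathcal A$, and that (3.5) hold for all types. The first requirement imposes at most $C\,d(\mathcal B_\lambda)$ linear conditions. There are at most $Csj^n$ types with $|\rho|=j\ge1$. The total number of conditions is therefore at most
$$Cd_0\,(1+s/h_0)\,e^{-\lambda/3T}.$$
By Proposition 2.4, $e^{-\lambda/3T}\le\mu^{-2c}$ for some $c>0$ depending on $\epsilon_0$. If $s\le\mu^ch_0$ and $\mu$ is large, (3.2) shows that there are fewer than $d(\mathcal S)$ conditions. Hence some solution $Q$ satisfies $Q(f)\ne0$ for some $f\in\mathcal F$.

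We have $Q(f)=Q'_\alpha(f)$ for every chart. By (3.4) and (3.5),
$$\operatorname{ord}_PQ(f)\ge\operatorname{ord}_Pf^*(\Gamma-C\lambda H)$$
at every point $P$ over $\mathbb C$. Over $\infty$ the cover is unramified, $f(P)\in X_0$, and $d/dt$ is a regular vector field. So $Q(f)$ has poles of order less than $E$ there. The divisor of $Q(f)$ has degree zero, and (3.3) gives
$$0\ge(\varepsilon N/a-C\lambda)\,h(f)-Th_0.$$
Fix $\epsilon_0$ so that $C\lambda\le\varepsilon N/2a$. As $h(f)\ge h_0$ and $N\ge cT\log\mu$, the right-hand side is positive for $\mu$ large. This is a contradiction. ∎

## 4. On the number of integral curves

It remains to convert the differential equations into a count. For $f\in\mathcal F$ of height $h$, write $\bar f=[\theta_0:\theta_1:\cdots]$, where the $\theta_i$ are coprime polynomials of degree at most $h$ and $\theta_0$ is monic of degree $h$. Put $\Pi=\prod_{p\in S}(t-p)$.

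Let $\mathcal Y_{h,u}$ be the set of all tuples $\theta$ of polynomials of degree at most $h$, with $\theta_0$ monic of degree $h$, which satisfy the equations of $X/G$ and for which $\theta_0\Pi$ has at most $u$ distinct roots. The last condition is the vanishing of some minors of a Sylvester matrix. So $\mathcal Y_{h,u}$ is defined by equations of degree at most $Cs$ in at most $Ch$ variables. The next lemma is a form of Arakelov's rigidity argument.

**(4.1) Lemma.** *If $\theta$ represents $f\in\mathcal F$ and $\theta_0\Pi$ has exactly $u$ distinct roots, then $\theta$ is an isolated point of $\mathcal Y_{h,u}$.*

*Proof.* A small holomorphic disc $\mathbb D\to\mathcal Y_{h,u}$ centered at $\theta$ defines a holomorphic map $\mathbb P^1\times\mathbb D\to X/G$. The roots of $\theta_0\Pi$ cannot split. They form $u$ disjoint graphs over $\mathbb D$, which include $S\times\mathbb D$.

On the complement of these graphs, $X_0\to X_0/G$ pulls back to an étale $G$-cover. This complement retracts onto its central fibre, so the cover is the restriction of $B_f\times\mathbb D$. Since $X\to X/G$ is finite, we obtain a holomorphic map $\Phi:B_f\times\mathbb D\to X$ extending $f$.

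The divisor $\Phi^{-1}(D)$ lies over the graphs. Since $f^{-1}(D)$ lies over $S$, it lies over $S\times\mathbb D$. If $\tau$ is the coordinate of $\mathbb D$, then $\dot\Phi=\partial\Phi/\partial\tau$ is therefore a section of $\Phi^*\Omega^\vee$. Each $\omega_i(\dot\Phi,\dots,\dot\Phi)$ is a section of $\Phi^*\mathcal O(-\Gamma_i)$, which has negative degree on the fibres, and so it vanishes. Hence $\dot\Phi=0$ and the disc is constant. ∎

By (0.7), and since $u\le Cs$, we get for every $h_0\ge1$
$$\#\{f\in\mathcal F\,;\ h(f)\le h_0\}\le s^{Ch_0}.\tag{4.2}$$

**(4.3) Lemma.** *If $\mathcal F$ satisfies a regular system of rank $0$ and complexity $\kappa\le s$, then $|\mathcal F|\le s^{C\kappa}$.*

*Proof.* We may assume that $h$ and $u$ are the same for all $f$. Put $\phi_i=Z_i/Z_0\in\mathcal O_1$. By Lemma 1.6, the $\partial^j\phi_i$ with $j\le2h$ are equal in $\mathcal A$ to polynomials over $K$, of degree at most $s^C$, in the initial variables and a basis of $\mathcal O_1$.

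Choose a general point $p_0\in\mathbb C$, and a point above it on each $B_f$. Let $z(f)\in\mathbb C^k$, where $k\le C\kappa$, be the values of all these variables at that point. The Taylor coefficients of $\phi_i(f)$ up to order $2h$ are then fixed polynomials of degree at most $s^C$ in $z(f)$.

Consider the following linear system in $\theta'$, with $\theta'_0$ monic of degree $h$ and $\deg\theta'_i\le h$:
$$\theta'_0\,\phi_i\equiv\theta'_i\mod(t-p_0)^{2h+1}.$$
Its coefficients are polynomials in $z$. For $z=z(f)$, its only solution is the tuple $\theta$ of $f$. Indeed $\theta'_0\theta_i-\theta_0\theta'_i$ has degree at most $2h$, hence vanishes, and the $\theta_i$ are coprime.

Apply Cramer's rule to a general square system of linear combinations of these equations. This gives a rational map $\Theta$ of degree at most $s^C$, whose denominator is non-zero at each $z(f)$, with $\Theta(z(f))=\theta$. Away from the zeros of the denominator, $\Theta^{-1}(\mathcal Y_{h,u})$ has at most $s^{C\kappa}$ irreducible components by (0.7). By Lemma 4.1, $\Theta$ is constant on any component which contains some $z(f)$. ∎

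*Proof of Theorem 0.5.* By (1.2) and (4.2), we may assume that $s$ is large. With $c$ as in Proposition 3.1, put
$$\mu_0=\big\lceil s^{1/(2\cdot5^n)}\big\rceil,\qquad\mu_{j+1}=\mu_j^5,\qquad\kappa_0=1,\qquad\kappa_{j+1}=2\mu_j^4,\qquad h_0=\lceil s\mu_0^{-c}\rceil.$$
Then $\mu_j\ge C\kappa_j$, $s\le\mu_j^ch_0$ and $\kappa_n\le\sqrt s$. We claim that, for $0\le j\le n$, the curves of $\mathcal F$ of height at least $h_0$ can be divided into at most $\kappa_0\cdots\kappa_j$ subsets, each satisfying a regular system of rank $n-j$ and complexity $\kappa_j$.

For $j=0$ the system is empty. Take a non-empty subset at a stage $j<n$, and put $r=n-j$. Proposition 3.1 with $\mu=\mu_j$ gives a non-zero polynomial $F^{(0)}$ over $K$ in the $\xi_{i,j'}$, $i\le r$, which vanishes on this subset. Its degree and order are at most $\kappa_{j+1}$.

Let $F^{(k+1)}$ be the partial derivative of $F^{(k)}$ with respect to a variable of highest order occurring in it. After at most $\kappa_{j+1}$ steps we reach a non-zero element of $K$. Sort the curves by the last $k$ such that $F^{(k)}(f)=0$. On each class, after renumbering the first $r$ indices, we can add $F_r=F^{(k)}$ to the regular system. This proves the claim.

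Lemma 4.3 and (4.2) now give $|\mathcal F|\le s^{C\sqrt s}+s^{Ch_0}$. As $h_0\le2s^{1-c/(2\cdot5^n)}$, the theorem follows. ∎

*Proof of Theorem 0.2.* Let $M$ be the moduli space of curves of genus $g$ with symplectic level 3 structure, on which $G_1=\mathrm{Sp}_{2g}(\mathbb Z/3)$ acts. Choose an equivariant smooth projective compactification $X_1$ with simple normal crossing boundary $D_1$, and a $G_1$-invariant very ample line bundle $A_1$. Put $\Omega_1=\Omega^1_{X_1}(\log D_1)$. The conclusion of (0.6) also holds for $g=1$, where $\Omega_1$ is an ample line bundle.

It follows that $S^j\Omega_1\otimes A_1^{C-\lfloor j/e\rfloor}$ is generated over $M$ by global sections for all $j\ge0$. By Pieri's rule, each Schur summand of $\Omega_1^{\otimes\ell}$ is a summand of a tensor product of at most $\dim M$ symmetric powers. Hence $\Omega_1^{\otimes\ell}\otimes A_1^{C-\lfloor\ell/e\rfloor}$ is generated over $M$ for all $\ell\ge0$, with a larger $C$.

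We may assume that $B$ has a map $t:B\to\mathbb P^1$ of degree exactly $\gamma$. Put $X=X_1^\gamma$, $D=X\smallsetminus M^\gamma$ and $G=G_1^\gamma\rtimes\mathfrak S_\gamma$. Let $A_{(i)}$ be the pull-back of $A_1$ from the $i$-th factor, and let $A=\bigotimes A_{(i)}$. Over $X^\circ=M^\gamma$, the bundle $\Omega^{\otimes a}$ is generated by morphisms from the line bundles
$$L=\bigotimes_iA_{(i)}^{\lfloor\ell_i/e\rfloor-C},\qquad\ell_1+\dots+\ell_\gamma=a.$$

Let $S'$ be the union of $t(S)$ and the branch locus of $t$. By the Riemann–Hurwitz formula, $|S'|\le\chi+2\gamma$. Consider a non-isotrivial family over $B\smallsetminus S$. For $p\notin S'$, take all orderings of $t^{-1}(p)$, together with level structures on the $\gamma$ corresponding fibres. These data form a principal $G$-cover of $\mathbb P^1\smallsetminus S'$ with an equivariant map to $M^\gamma$. A connected component, once compactified, is an $S'$-integral curve $f$.

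As $B$ is connected, $G_f$ permutes the factors transitively, so the numbers $\deg_fA_{(i)}$ are all equal. Consequently
$$\deg_fL\ge\Big(\frac a{e\gamma}-C-1\Big)\deg_fA\ge\deg_fA$$
for a fixed large $a$, and Theorem 0.5 applies.

Finally, $\bar f$ determines the moduli map of the family up to at most $\gamma$ choices. Indeed, the germ of the moduli map at a general point of $B$ is one of the $\gamma$ branches described by $\bar f$. Therefore $\mathcal N_g(B,S)\le\gamma\exp(C(\chi+2\gamma)^{1-c})$, with constants depending only on $g$ and $\gamma$. ∎

*Proof of Corollary 0.3.* If two stable curves over $\mathbb P^1$ have the same moduli map, their scheme of isomorphisms is finite, unramified and surjective over $\mathbb P^1$ ([DM69], Thm. 1.11). It has a section because $\mathbb P^1$ is simply connected. So the two curves are isomorphic, and Theorem 0.2 applies. ∎

**(4.4) Remark.** The exponent $c$ obtained here is very small, and we do not determine the true growth of $\mathcal N_g(B,S)$. Rotating one family over $\mathbb P^1$ by roots of unity shows that it can be at least linear in $s$. We also do not know whether the dependence on the gonality can be removed. The proof uses the regular vector field $d/dt$. On a base of large genus, the poles of a rational vector field would cost a multiple of $mq$ in Step 3, and the gain $Nh(f)$ does not cover this when $s$ is comparable with $q$.
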